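\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\dist}{\operatorname{dist}}

\title{Partial Regularity of Length Minimizers\\ for Smooth Sub-Riemannian Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sub-Riemannian length minimizers can be abnormal, and they can fail to be smooth. Sussmann proved that, for real-analytic structures, they are analytic on an open dense set of times. We establish the corresponding result without analyticity: on every $C^\infty$ sub-Riemannian manifold, every length minimizer parametrized by arc length is $C^\infty$ on an open dense subset of its domain. There is no restriction on the dimension, the rank or the step. The theorem extends to control-affine problems whose cost satisfies a H\"older lower bound with respect to the final point. The two main ingredients are a reduced problem, selected by the minimizer itself and accurate to infinite order along it, and an estimate anchored on the extremal, which rules out abnormal multipliers for this reduced problem. Three examples show the role of the exceptional set, of the infinite-order reduction and of the H\"older bound.
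\end{abstract}

\section{Introduction}
\label{sec:intro}

The \emph{regularity of length minimizers} is one of the basic questions of sub-Riemannian geometry \cite{Montgomery2002,Agrachev2014}. A minimizer parametrized by arc length solves an optimal control problem with fixed endpoints, and it is Lipschitz by definition. If it has a normal Pontryagin multiplier, it solves a smooth Hamiltonian system and is therefore smooth. Some minimizers, however, have only abnormal multipliers \cite{Montgomery1994}. For those, the first-order conditions do not involve the metric and need not determine the control.

It is now known that minimizers need not be smooth \cite{Chitour2025}, even at interior points \cite{Rossi2026}; see also \cite{Cavallucci2026}. Positive results are available in several classes. Minimizers are smooth for generic distributions of rank at least three \cite{Chitour2006}, and under a coercive generalized Legendre condition \cite{Boarotto2026}. They are of class $C^1$ in rank two and step at most four \cite{Barilari2020}, in analytic three-dimensional manifolds \cite{Belotto2022}, and for analytic equiregular metabelian distributions of rank two \cite{LeDonne2024}. For an arbitrary smooth structure, much less is known. Minimizers have no corners \cite{Hakavuori2016}, they have a line among their tangents at each interior point \cite{Monti2018,Hakavuori2023}, and their velocity is H\"older continuous in an $L^p$ sense \cite{Lokutsievskiy2023}. None of these general results provides a single interval on which the minimizer is of class $C^1$.

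The situation is better in the real-analytic category. There, a theorem of Sussmann \cite{Sussmann2014} states that every minimizer is analytic on an open dense set of times. To our knowledge, it has remained open whether this partial regularity holds for smooth structures; the recent accounts in \cite{LeDonne2024,Chitour2025} record it under the analyticity assumption only.

This assumption is more than a convenience. The analytic proof relies on stratifications, whereas the zero set of a smooth function can be any closed set. Moreover, for general smooth optimal control problems, partial regularity is false, because an arbitrary measurable control can be the only optimal one \cite{Sussmann1986}. A proof in the smooth case must therefore use a property which distinguishes sub-Riemannian problems from these examples.

In this paper we prove that \emph{every length minimizer of a smooth sub-Riemannian structure, parametrized by arc length, is smooth on an open dense set of times} (Corollary~\ref{cor:SR}). The distinguishing property is the H\"older continuity of the distance, and the result holds for all control-affine problems which share it (Theorem~\ref{thm:main}).

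\paragraph{Relation to the analytic theory.}
The closest earlier work is \cite{Sussmann2014}; see also \cite{Belotto2025}. Its strategy is to restrict the problem to submanifolds containing an arc of the minimizer, until this arc becomes normal. We keep this strategy, as well as the classical description of abnormal extremals as characteristic curves \cite{Hsu1992}. In the smooth case, however, the restricted distributions need not have constant rank, and the characteristic directions need not define a foliation. Our contribution is to show that both properties hold to infinite order along an arc of the given curve, and that this is enough. A more detailed comparison is made in Remark~\ref{rem:comparison}.

\paragraph{Approach.}
Our construction resembles one in the turnpike analysis of Maslovskaya, Ober-Bl\"obaum and Wembe \cite{Maslovskaya2026}. For problems with an Abelian symmetry and prescribed final values, these authors let the actual extremal select the reduced problem through its multiplier. They compare the solution with a trim, that is, a motion along a symmetry orbit, which is anchored at a point of the solution itself. Integration from the anchor then gives exponentially small errors, with constants independent of the horizon. A reference computed from the boundary data alone is much less accurate.

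We work on short horizons, where errors of infinite order play the role of exponentially small ones. First, the minimizer selects a reduced problem, in which we eliminate every state variable that is a smooth function of time and of the other variables along the curve. The boundary conditions on the eliminated variables are then met up to an error of infinite order, which the H\"older bound absorbs. Second, an abnormal multiplier of the reduced problem selects an Abelian symmetry, again up to infinite order, and the extremal moves along its orbits. We compare the extremal with the orbit anchored at any of its points. The estimates are uniform in the anchor, so Whitney's extension theorem turns them into one more smooth relation between the state variables. Since no such relation is left, the multiplier must be normal. The hyperbolicity used in \cite{Maslovskaya2026} is replaced here by flatness, and our proofs do not depend on the theorems of that paper.

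Section~\ref{sec:setting} presents the problem, the notion of a full curve and the assumptions. The reduced problem is constructed in Section~\ref{sec:reduced}, and the regularity theorem is proved in Section~\ref{sec:regularity}. Section~\ref{sec:examples} contains three examples and Section~\ref{sec:conclusion} some concluding remarks. Four lemmas are proved in the Appendix.

\section{Problem setting and standing assumptions}
\label{sec:setting}

\subsection{Problem statement}

Let $M$ be a smooth manifold of dimension $n$, where smooth always means $C^\infty$. We study the problem
\begin{equation}
\begin{aligned}
\min_{u\in L^\infty([0,T];\R^m)}\; J(u)&=\int_0^T L(q(t),u(t))\,dt,\\
\text{s.t.}\quad \dot q(t)&=X_0(q(t))+\sum_{i=1}^m u_i(t)X_i(q(t)),\\
q(0)&=q_0,\qquad q(T)=q_f .
\end{aligned}
\label{eq:OCP}
\end{equation}
The vector fields $X_0,\dots,X_m$ need not be linearly independent. We write $q_u$ for the trajectory issued from $q_0$ with control $u$, and $J(u)$ for its cost, whether or not it ends at $q_f$. We fix an admissible control $\bar u$, its trajectory $\bar q$, and an auxiliary Riemannian distance $\dist$ on $M$. If $u$ is close to $\bar u$ in $L^\infty$, then $q_u$ is defined on all of $[0,T]$.

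The sub-Riemannian case corresponds to $X_0=0$ and $L=\frac12|u|^2$, with $X_1,\dots,X_m$ \emph{bracket generating}: these fields and their iterated Lie brackets span every tangent space.

\subsection{Full curves}
\label{subsec:full}

All intervals below are compact with nonempty interior. Given a Lipschitz curve $z:I\to\R^d$, we denote its graph by $\hat z(t)=(t,z(t))$. Consider a smooth function, vector field or differential form defined near $\hat z(I)$. It \emph{vanishes along $z$} if it is zero at every point of $\hat z(I)$. It is \emph{flat along $z$} if its coefficients and all their partial derivatives vanish along $z$. Flatness does not depend on the coordinates, and it is preserved by differentiation and by multiplication with smooth functions.

\begin{definition}[Full curve]
\label{def:full}
A Lipschitz curve $z:I\to\R^d$ is \emph{full} if, for every subinterval $I'\subset I$, every smooth function which vanishes along $z|_{I'}$ is flat along $z|_{I'}$.
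\end{definition}

Restrictions of full curves are full. We allow $d=0$, in which case the curve is full. The definition implies the following property, which we use repeatedly:
\begin{equation}
\parbox{0.8\textwidth}{\emph{No component of a full curve is, on a subinterval, a smooth function of $t$ and of the other components.}}
\label{eq:norelation}
\end{equation}
Indeed, such a relation would give a function which vanishes along the curve and has a nonzero differential. Conversely, eliminating all such relations produces a full curve.

\begin{lemma}[Splitting]
\label{lem:splitting}
Let $q:I\to\R^n$ be Lipschitz. There exist a subinterval $I'$, a splitting $q=(x,y)\in\R^d\times\R^{n-d}$ of the coordinates, up to a permutation, and a smooth map $Y:\R^{1+d}\to\R^{n-d}$ such that $x|_{I'}$ is full and $y(t)=Y(t,x(t))$ on $I'$.
\end{lemma}

See Appendix~\ref{app:splitting} for the proof. We also need an elementary fact about ranks.

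\begin{remark}[Constant rank along a curve]
\label{rem:rank}
Let $A$ be a smooth matrix function near $\hat z(I)$, and let $\rho$ be the maximum of its rank on $\hat z(I)$. Choose a $\rho\times\rho$ submatrix which is invertible at some point of $\hat z(I)$. After shrinking $I$, this submatrix is invertible near $\hat z(I)$. At each point of $\hat z(I)$, the other rows of $A$ are then linear combinations of the $\rho$ selected rows. Off the graph, the rank may be larger than $\rho$.
\end{remark}

\subsection{Standing assumptions}

\begin{assumption}[Standing assumptions]
\label{ass:standing}
The data and the pair $(\bar q,\bar u)$ satisfy two conditions.
\begin{itemize}
\item[(S1)] \emph{Regularity and convexity.} The fields $X_0,\dots,X_m$ are smooth. The function $L$ is of class $C^1$ and strictly convex in $u$. There is a compact set $\mathcal K\subset M\times\R^m$, containing $(\bar q(t),\bar u(t))$ for a.e.\ $t$, near which $L$ is smooth and $\nabla^2_{uu}L$ is positive definite.
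\item[(S2)] \emph{H\"older calmness.} There exist $C_0,\nu,\varepsilon_0>0$ such that
\begin{equation}
J(u)\geq J(\bar u)-C_0\dist\big(q_u(T),q_f\big)^\nu
\qquad\text{whenever }\|u-\bar u\|_\infty\leq\varepsilon_0 .
\label{eq:calm}
\end{equation}
\end{itemize}
\end{assumption}

\begin{remark}[On (S1)--(S2)]
Condition (S1) holds when the fields are smooth and $L=f^0(q)+\frac12u^\top Ru$, with $f^0$ smooth and $R$ positive definite. It also allows the square of a Finsler norm, which is in general not smooth at $u=0$. Condition (S2) implies that $\bar u$ is a local minimizer. For $\nu=1$ it is the usual calmness condition \cite{Clarke1983}, which forces normality. For $\nu<1$ it does not, since the next lemma applies to all sub-Riemannian minimizers.
\end{remark}

\begin{lemma}
\label{lem:calm}
Assume (S1), that $X_0=0$ and that $X_1,\dots,X_m$ are bracket generating. If $\bar u$ is a global minimizer of \eqref{eq:OCP}, then (S2) holds.
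\end{lemma}

This is a consequence of the ball--box theorem; see Appendix~\ref{app:calm}.

\section{Reduced optimal control problem}
\label{sec:reduced}

We first recall the Pontryagin conditions for time-dependent data. We then construct the reduced problem and show that the given minimizer is one of its extremals. Assumption~\ref{ass:standing} is in force throughout.

\subsection{Pontryagin conditions}

Consider on $I=[t_0,t_1]$ a system and a cost of the form
\begin{equation}
\dot x=f(t,x)+F(t,x)v,\qquad \mathcal J(v)=\int_I\ell(t,x,v)\,dt,\qquad x\in\R^d,
\label{eq:system}
\end{equation}
and a trajectory $\bar x$ with bounded control $\bar v$. The data are defined for $(t,x)$ near the graph of $\bar x$, with $f,F$ smooth and $\ell$ of class $C^1$. The Hamiltonian is
\[
H(t,x,p,p^0,v)=p^\top\big(f(t,x)+F(t,x)v\big)+p^0\ell(t,x,v).
\]
An \emph{extremal lift} of $(\bar x,\bar v)$ is a nonzero pair $(p(\cdot),p^0)$, with $p$ Lipschitz and $p^0\in\{0,1\}$, such that
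\begin{equation}
\dot p=-\nabla_xH,\qquad \nabla_vH=0\qquad\text{a.e.\ along }(\bar x,\bar v).
\label{eq:PMP}
\end{equation}
It is \emph{normal} if $p^0=1$ and \emph{abnormal} if $p^0=0$. In the abnormal case $p$ solves a homogeneous linear equation, so it never vanishes.

Let $x_v$ be the solution of \eqref{eq:system} with $x_v(t_0)=\bar x(t_0)$, and set $E(v)=x_v(t_1)$. The maps $E$ and $\mathcal J$ are of class $C^1$ near $\bar v$ in $L^\infty$. If $p$ solves the first equation in \eqref{eq:PMP}, an integration by parts gives
\begin{equation}
p(t_1)^\top DE(\bar v)w+p^0D\mathcal J(\bar v)w=\int_I(\nabla_vH)^\top w\,dt,\qquad w\in L^\infty .
\label{eq:duality}
\end{equation}
Hence every nontrivial linear relation between $DE(\bar v)$ and $D\mathcal J(\bar v)$ yields an extremal lift.

\subsection{Reduced problem}
\label{subsec:ROCP}

Let $I\subset[0,T]$ be any interval. We shrink it finitely many times, keeping the same name. First we arrange that $\bar q(I)$ lies in a chart. By Lemma~\ref{lem:splitting}, we may then assume that
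\begin{equation}
\bar q(t)=\big(\bar x(t),Y(t,\bar x(t))\big)\quad\text{on }I,\qquad \bar x:I\to\R^d\ \text{full}.
\label{eq:split}
\end{equation}
Let $V^x(t,x,u)$ and $V^y(t,x,u)$ be the $x$- and $y$-components of $X_0+\sum_iu_iX_i$ at the point $(x,Y(t,x))$. The failure of the control $u$ to preserve the relation $y=Y(t,x)$ is measured by the \emph{defect}
\begin{equation}
\delta(t,x,u):=V^y(t,x,u)-\partial_tY(t,x)-D_xY(t,x)\,V^x(t,x,u).
\label{eq:defect}
\end{equation}
It is affine in $u$, say $\delta=g(t,x)+G(t,x)u$. Differentiating \eqref{eq:split} gives
\begin{equation}
\delta(t,\bar x(t),\bar u(t))=0\qquad\text{for a.e.\ }t\in I .
\label{eq:defectzero}
\end{equation}

Apply Remark~\ref{rem:rank} to $G$. It selects $\rho$ of the equations $\delta=0$ and $\rho$ components of $u$. We solve these equations for these components and denote by $v\in\R^{m-\rho}$ the remaining components. Near the graph of $\bar x$, this gives a smooth feedback
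\[
u=U(t,x,v),
\]
which is affine and injective in $v$. By \eqref{eq:defectzero}, $\bar u(t)=U(t,\bar x(t),\bar v(t))$ a.e., where $\bar v$ collects the corresponding components of $\bar u$.

The remaining defect has the form
\[
\delta(t,x,U(t,x,v))=r_0(t,x)+r_1(t,x)v
\]
with $r_0,r_1$ smooth. For a.e.\ $t$, the linear system $\delta(t,\bar x(t),u)=0$ is solvable by \eqref{eq:defectzero}, and its matrix has rank $\rho$. It is therefore equivalent to the $\rho$ selected equations. Thus $r_0$ and $r_1$ vanish at $(t,\bar x(t))$ for a.e.\ $t$, and for all $t$ by continuity. Since $\bar x$ is full, they are flat along $\bar x$. By Taylor's formula, for every $k\in\N$ there is $C_k$ such that
\begin{equation}
|r_0(t,x)|+|r_1(t,x)|\leq C_k|x-\bar x(t)|^k
\label{eq:flat}
\end{equation}
for $t\in I$ and $x$ in a fixed small ball around $\bar x(t)$.

\begin{definition}[Reduced problem]
\label{def:ROCP}
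The problem $\mathrm{ROCP}$ on $I=[t_0,t_1]$ is
\begin{equation*}
\begin{aligned}
\min_{v\in L^\infty(I;\R^{m-\rho})}\;\mathcal J(v)&=\int_IL\big((x,Y(t,x)),\,U(t,x,v)\big)\,dt,\\
\text{s.t.}\quad \dot x&=V^x\big(t,x,U(t,x,v)\big),\\
x(t_0)&=\bar x(t_0),\qquad x(t_1)=\bar x(t_1).
\end{aligned}
\end{equation*}
It has the form \eqref{eq:system}, and $(\bar x,\bar v)$ is admissible for it.
\end{definition}

\subsection{Boundary conditions and extremals}

A trajectory of $\mathrm{ROCP}$ does not in general lift to an admissible trajectory of \eqref{eq:OCP}, because the defect is nonzero off the graph. The next result shows that the resulting error in the final condition is negligible.

\begin{proposition}[Minimality up to infinite order]
\label{prop:almost}
For every $k\in\N$ there exists $C_k>0$ such that every $v$ close to $\bar v$ in $L^\infty$ with $E(v)=E(\bar v)$ satisfies
\begin{equation}
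\mathcal J(v)\geq\mathcal J(\bar v)-C_k\|v-\bar v\|_\infty^k .
\label{eq:almost}
\end{equation}
\end{proposition}

\begin{proof}
Set $\varepsilon=\|v-\bar v\|_\infty$ and fix an integer $N\geq\max\{k,k/\nu\}$. The implicit constants below do not depend on $v$. Gronwall's lemma gives $\|x_v-\bar x\|_\infty=O(\varepsilon)$. Define
\[
u(t)=U(t,x_v(t),v(t))\quad\text{on }I,\qquad u(t)=\bar u(t)\quad\text{on }[0,T]\setminus I,
\]
so that $\|u-\bar u\|_\infty=O(\varepsilon)$.

Consider on $I$ the curve $\tilde q(t)=(x_v(t),Y(t,x_v(t)))$. It agrees with $\bar q$ at $t_0$ and at $t_1$. By \eqref{eq:defect},
\[
\frac{d}{dt}\tilde q=X_0(\tilde q)+\sum_{i=1}^mu_iX_i(\tilde q)-\big(0,\delta(t,x_v,u)\big),
\]
and the last term is $O(\varepsilon^N)$ by \eqref{eq:flat}. We have $q_u=\bar q$ on $[0,t_0]$. Gronwall's lemma now yields
\[
\sup_I\dist(q_u,\tilde q)=O(\varepsilon^N),\qquad \sup_{[t_1,T]}\dist(q_u,\bar q)=O(\varepsilon^N).
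\]
Since $L$ is locally Lipschitz and $\mathcal J(v)=\int_IL(\tilde q,u)\,dt$, it follows that
\[
\mathcal J(v)-\mathcal J(\bar v)=J(u)-J(\bar u)+O(\varepsilon^N).
\]
By \eqref{eq:calm}, the right-hand side is at least $-C(\varepsilon^{N\nu}+\varepsilon^N)$, which proves \eqref{eq:almost}.
\end{proof}

\begin{corollary}[Extremals]
\label{cor:extremal}
The pair $(\bar x,\bar v)$ has an extremal lift for $\mathrm{ROCP}$.
\end{corollary}

\begin{proof}
If $DE(\bar v)$ is not surjective, choose $p(t_1)\neq0$ orthogonal to its range and $p^0=0$ in \eqref{eq:duality}. Otherwise, let $w\in\ker DE(\bar v)$. The implicit function theorem gives controls $v_\varepsilon=\bar v+\varepsilon w+o(\varepsilon)$ with $E(v_\varepsilon)=E(\bar v)$, for small $\varepsilon$ of both signs. Then \eqref{eq:almost} with $k=2$ implies $D\mathcal J(\bar v)w=0$. Hence $D\mathcal J(\bar v)$ factors through $DE(\bar v)$, and \eqref{eq:duality} gives a normal lift.
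\end{proof}

\begin{lemma}[Normal extremals]
\label{lem:normal}
If $(\bar x,\bar v)$ has a normal lift for $\mathrm{ROCP}$, then $\bar q$ is smooth on $I$, and $\bar u$ agrees a.e.\ on $I$ with a smooth function.
\end{lemma}

\begin{proof}
Since $U$ is affine and injective in $v$, the running cost $\ell$ of $\mathrm{ROCP}$ is strictly convex in $v$. By (S1), it is smooth with $\nabla^2_{vv}\ell$ positive definite near the compact set
\[
\mathcal K'=\big\{(t,\bar x(t),v):\ t\in I,\ \big(\bar q(t),U(t,\bar x(t),v)\big)\in\mathcal K\big\}.
\]
The map $\Phi(t,x,v)=(t,x,\nabla_v\ell(t,x,v))$ is therefore injective, and it is a smooth diffeomorphism on a neighborhood of $\mathcal K'$.

By \eqref{eq:PMP}, $\Phi(t,\bar x,\bar v)=(t,\bar x,-F^\top p)$ for a.e.\ $t$. The right-hand side is continuous in $t$, so it belongs to the compact set $\Phi(\mathcal K')$ for all $t\in I$. Inverting $\Phi$ expresses $\bar v$ a.e.\ as a smooth function of $(t,\bar x,p)$. Then $(\bar x,p)$ solves a smooth differential equation and is smooth. The same follows for $\bar v$, for $\bar q=(\bar x,Y(t,\bar x))$ and for $\bar u=U(t,\bar x,\bar v)$.
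\end{proof}

\section{Partial regularity theorem}
\label{sec:regularity}

It remains to exclude abnormal lifts of the reduced problem. We state the main theorem first, then the preliminary results, and then give its proof.

\subsection{Main result}

\begin{theorem}[Partial regularity]
\label{thm:main}
Under Assumption~\ref{ass:standing}, there is an open dense set $\mathcal O\subset[0,T]$ on which $\bar q$ is smooth and $\bar u$ agrees almost everywhere with a smooth function.
\end{theorem}

Three results prepare the proof. Lemma~\ref{lem:symmetry} associates an Abelian symmetry with an abnormal multiplier and shows that the extremal moves along its orbits. Lemma~\ref{lem:anchor} compares such a motion with a reference anchored at one of its points and produces a smooth relation between its coordinates. Proposition~\ref{prop:noabnormal} deduces that a full trajectory has no abnormal lift. Optimality is not used in any of them.

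\begin{lemma}[Symmetry selected by the multiplier]
\label{lem:symmetry}
Let $p$ be an abnormal lift of a trajectory $(\bar x,\bar v)$ of \eqref{eq:system}. Assume that
\begin{equation}
\bar x(t)=\Xi(\hat z(t)),\qquad p(t)=\Pi(\hat z(t)),\qquad t\in I,
\label{eq:liftsplit}
\end{equation}
where $\Xi,\Pi$ are smooth and $z$ is full. Define the one-form
\begin{equation}
\theta:=\Pi^\top\big(d\Xi-f(t,\Xi)\,dt\big)
\label{eq:theta}
\end{equation}
near the graph of $z$. After shrinking $I$, there exist a splitting of the coordinates $(t,z)=(a,b)$, with $a=(a_0,\dots,a_\kappa)$ and $a_0=t$, and smooth vector fields
\[
Z_j=\partial_{a_j}+B_j(a,b)\cdot\partial_b,\qquad j=0,\dots,\kappa,
\]
with the following properties, where $\hat z(t)=(a(t),b(t))$:
\begin{itemize}
\item[(a)] $\theta(Z_j)$, $\iota_{Z_j}d\theta$ and $[Z_i,Z_j]$ are flat along $z$ for all $i,j$;
\item[(b)] $\frac{d}{dt}\hat z(t)=\sum_j\dot a_j(t)\,Z_j(\hat z(t))$ for a.e.\ $t\in I$.
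\end{itemize}
\end{lemma}

The lemma is proved in Appendix~\ref{app:symmetry}. By (a) and Cartan's formula, the fields $Z_j$ commute and preserve $\theta$ up to flat terms. In this sense the $a_j$ are cyclic variables. By (b), the extremal moves only in the cyclic directions, as a trim does, although its velocity need not be constant.

\begin{lemma}[Anchored estimate]
\label{lem:anchor}
Let $a=(a_0,\dots,a_\kappa):I\to\R^{\kappa+1}$ be Lipschitz, with $a_0(t)=t$. Let $c_\alpha:I\to\R$, $\alpha\in\N^{\kappa+1}$, be Lipschitz functions such that
\begin{equation}
\dot c_\alpha=\sum_{j=0}^\kappa c_{\alpha+e_j}\,\dot a_j\qquad\text{a.e., for every }\alpha,
\label{eq:chain}
\end{equation}
where $e_0,\dots,e_\kappa$ are the unit multi-indices. For $s\in I$ and $k\in\N$, define the reference anchored at $s$ by
\[
c^\circ_{\alpha,k}(t;s):=\sum_{|\beta|\leq k}c_{\alpha+\beta}(s)\,\frac{(a(t)-a(s))^\beta}{\beta!}.
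\]
\begin{itemize}
\item[(i)] There are constants $C_{\alpha,k}$ such that
\begin{equation}
|c_\alpha(t)-c^\circ_{\alpha,k}(t;s)|\leq C_{\alpha,k}|t-s|^{k+1}\qquad\text{for all }s,t\in I .
\label{eq:anchor}
\end{equation}
\item[(ii)] There is a smooth function $h:\R^{\kappa+1}\to\R$ with $c_0(t)=h(a(t))$ on $I$.
\end{itemize}
\end{lemma}

Appendix~\ref{app:anchor} contains the proof, which consists of repeated integration from the anchor followed by Whitney's extension theorem.

\begin{proposition}[Full trajectories have no abnormal lift]
\label{prop:noabnormal}
Let $(\bar x,\bar v)$ be a trajectory of \eqref{eq:system}. If $\bar x$ is full, then it has no abnormal lift.
\end{proposition}

\begin{proof}
Suppose that $p$ is an abnormal lift; in particular $d\geq1$. Apply Lemma~\ref{lem:splitting} to the Lipschitz curve $(\bar x,p)$. On a subinterval we obtain \eqref{eq:liftsplit} with $z$ full, so Lemma~\ref{lem:symmetry} applies.

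\emph{Step 1 (All coordinates are cyclic).} Suppose that the block $b$ is not empty, and let $\varphi$ be one of its coordinates. Set
\[
c_\alpha(t):=(Z^\alpha\varphi)(\hat z(t)),\qquad Z^\alpha:=Z_0^{\alpha_0}\cdots Z_\kappa^{\alpha_\kappa}.
\]
These functions are Lipschitz. The difference $Z_jZ^\alpha\varphi-Z^{\alpha+e_j}\varphi$ is a finite sum of terms, each containing one commutator $[Z_j,Z_i]$. It is therefore flat along $z$, by Lemma~\ref{lem:symmetry}(a). Using Lemma~\ref{lem:symmetry}(b), we get
\[
\dot c_\alpha=\sum_j\dot a_j\,(Z_jZ^\alpha\varphi)(\hat z)=\sum_j\dot a_j\,c_{\alpha+e_j}\qquad\text{a.e.}
\]
By Lemma~\ref{lem:anchor}(ii), the component $\varphi$ of $z$ is a smooth function of $a$ along the curve. This contradicts \eqref{eq:norelation} for $z$.

Thus $b$ is empty, and the $Z_j$ are all the coordinate vector fields. By Lemma~\ref{lem:symmetry}(a), $\theta$ vanishes along $z$. The $dz$-components of \eqref{eq:theta} give
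\begin{equation}
p(t)^\top D_z\Xi(\hat z(t))=0,\qquad t\in I .
\label{eq:degenerate}
\end{equation}

\emph{Step 2 (A relation between the state variables).} Since $p(t)\neq0$, equation \eqref{eq:degenerate} shows that $D_z\Xi$ has rank less than $d$ along $z$. Apply Remark~\ref{rem:rank} to this matrix. It selects fewer than $d$ components $\Xi'$ of $\Xi$, and a splitting $z=(z',z'')$ with $D_{z'}\Xi'$ invertible. After shrinking $I$, the functions
\[
\tilde a:=(t,\Xi')\qquad\text{and}\qquad z''
\]
form a coordinate system near $\hat z(I)$.

Let $\psi$ be a component of $\Xi$ which is not in $\Xi'$. At each point of $\hat z(I)$, the differential $d\psi$ is a linear combination of the $d\tilde a_j$. In the coordinates $(\tilde a,z'')$, the derivative $\partial_{z''}\psi$ therefore vanishes along $z$. Since $z$ is full, it is flat along $z$. The functions $\tilde c_\alpha(t):=(\partial_{\tilde a}^\alpha\psi)(\hat z(t))$ consequently satisfy
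\[
\frac{d}{dt}\tilde c_\alpha=\sum_j\tilde c_{\alpha+e_j}\frac{d}{dt}\tilde a_j+(\partial_{\tilde a}^\alpha\partial_{z''}\psi)(\hat z)\cdot\dot z''
=\sum_j\tilde c_{\alpha+e_j}\frac{d}{dt}\tilde a_j\qquad\text{a.e.}
\]
By Lemma~\ref{lem:anchor}(ii), $\psi$ is a smooth function of $(t,\Xi')$ along the curve. In view of \eqref{eq:liftsplit}, one component of $\bar x$ is then a smooth function of $t$ and of other components of $\bar x$. This contradicts \eqref{eq:norelation} for $\bar x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal O$ be the set of times near which $\bar q$ is smooth and $\bar u$ agrees a.e.\ with a smooth function. It is open, so it suffices to show that it meets every interval.

Inside a given interval, Section~\ref{subsec:ROCP} provides a subinterval $I$ and a reduced problem whose trajectory $\bar x$ is full. By Corollary~\ref{cor:extremal}, this trajectory has an extremal lift. By Proposition~\ref{prop:noabnormal}, the lift is normal. Lemma~\ref{lem:normal} then shows that the interior of $I$ is contained in $\mathcal O$.
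\end{proof}

\subsection{Length minimizers}

\begin{corollary}[Sub-Riemannian and sub-Finsler minimizers]
\label{cor:SR}
Let $M$ carry one of the following structures:
\begin{itemize}
\item[(i)] a smooth sub-Riemannian structure, possibly of varying rank;
\item[(ii)] a smooth bracket-generating distribution of constant rank, with a norm whose square is smooth and has a positive definite fiberwise Hessian away from the zero section.
\end{itemize}
Then every length minimizer parametrized by arc length is smooth on an open dense subset of its domain.
\end{corollary}

\begin{proof}
Subarcs of minimizers are minimizers, and the conclusion is local. We may therefore replace $M$ by an open set on which the structure is given by bracket-generating fields $X_1,\dots,X_m$ and a norm $N(q,u)$ on the controls. In case (i) we have $N(q,u)=|u|$.

Let $\bar q:[0,T]\to M$ be the minimizer and $\bar u$ its control. In case (i) we take the control of least norm, which is measurable \cite[Chapter~3]{ABB2020}. Then $N(\bar q,\bar u)=1$ a.e. The function $L=\frac12N^2$ satisfies (S1) with
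\[
\mathcal K=\{(q,u):\ q\in\bar q([0,T]),\ N(q,u)=1\}.
\]
For every control $u$ with the same endpoints, the Cauchy--Schwarz inequality gives
\[
J(u)\geq\frac1{2T}\Big(\int_0^TN(q_u,u)\,dt\Big)^2\geq\frac T2=J(\bar u).
\]
Hence (S2) holds by Lemma~\ref{lem:calm}, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{remark}[Comparison with the analytic theorem \cite{Sussmann2014}]
\label{rem:comparison}
For analytic data, \cite{Sussmann2014} gives analyticity on an open dense set, which is more than smoothness. Three steps of the analytic approach need a substitute in the smooth case.
(a) Stratifications are replaced by Lemma~\ref{lem:splitting}. This lemma depends on the given curve, and it only turns vanishing into flatness.
(b) The exact restriction of the problem to a submanifold is replaced by $\mathrm{ROCP}$, which has a flat defect. Removing this defect is the only place where bracket generation is used, through (S2).
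(c) The leaves of a characteristic foliation are replaced by the anchored references of Lemma~\ref{lem:anchor}.
\end{remark}

\begin{remark}[Dimension of the reduced problem]
By \eqref{eq:norelation}, a curve which is both smooth and full has $d=0$. The proof thus shows that, for a minimizer, the splitting \eqref{eq:split} always ends with no state variable left. Reduced problems with $d\geq1$ serve to disprove the optimality of irregular curves, as in Example~2 below.
\end{remark}

\section{Examples}
\label{sec:examples}

The first example shows that the exceptional set cannot be removed. The second exhibits a flat defect which is not zero. The third shows that (S2) cannot be dropped.

\subsection{Example 1: A non-smooth minimizer}

On $\R^3$, take the orthonormal frame
\[
X_1=\partial_{x_1},\qquad X_2=\partial_{x_2}+(x_1^2-x_2^5)^2\,\partial_{x_3}.
\]
By \cite[Theorem~1.1]{Chitour2025}, the curve $t\mapsto(t^{5/2},t,0)$ is length minimizing on $[0,\varepsilon]$ for small $\varepsilon$, and its arc length parametrization is $C^2$ but not $C^3$. The exceptional set in Corollary~\ref{cor:SR} is here the initial time. Minimizers with an interior exceptional time are constructed in \cite{Rossi2026}.

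\subsection{Example 2: A nowhere smooth abnormal curve}

Let $\xi:[0,1]\to\R$ be Lipschitz, with $\xi(0)=0$ and $\dot\xi=\pm1$ a.e., each sign occurring with positive measure in every interval. Let $\phi\geq0$ be a smooth function on $\R^2$ whose zero set is the graph of $\xi$. On $\R^4$, with coordinates $(x,y_1,y_2,y_3)$, take the orthonormal frame
\begin{equation}
X_1=\partial_x,\qquad X_2=\partial_{y_2},\qquad X_3=\partial_{y_1}+\big(\phi(y_1,x)+y_2^2\big)\partial_{y_3}.
\label{eq:example}
\end{equation}
It is bracket generating, since $[X_2,[X_2,X_3]]=2\partial_{y_3}$. The curve $\bar q(t)=(\xi(t),t,0,0)$ has control $(\dot\xi,0,1)$ and constant speed, and it is $C^1$ on no interval.

Since $\phi$ and $d\phi$ vanish along $\xi$, the covector $dy_3$ is an abnormal lift of $\bar q$. It also annihilates all brackets $[X_i,X_j]$ along $\bar q$, which is the Goh condition. These necessary conditions therefore do not imply partial regularity.

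\medskip
\noindent\emph{Reduced problem.} The curve $\xi$ is full, since otherwise the argument of Appendix~\ref{app:splitting} would make it smooth on a subinterval. With $Y(t,x)=(t,0,0)$, the defect is
\[
\delta(t,x,u)=\big(u_3-1,\ u_2,\ \phi(t,x)u_3\big).
\]
The first two equations give $U=(v,0,1)$. The remaining defect is $\phi(t,x)$, which is flat along $\xi$ and positive elsewhere. Imposing $\delta=0$ exactly would leave no trajectory other than $\bar q$, and would give no information. In contrast, $\mathrm{ROCP}$ is the problem of minimizing $\frac12\int(1+v^2)\,dt$ subject to $\dot x=v$. Its extremals are affine, so no arc of $\bar q$ is minimizing, by Corollary~\ref{cor:extremal}.

\subsection{Example 3: A system with drift}

Keep the fields \eqref{eq:example}, but use $X_3$ as a drift. Consider
\[
\dot q=X_3+u_1X_1+u_2X_2,\qquad L=\tfrac12|u|^2,\qquad q(0)=0,\quad q(1)=(\xi(1),1,0,0).
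\]
Along any admissible trajectory we have $y_1=t$ and $\int_0^1(\phi(t,x)+y_2^2)\,dt=0$. Hence $x=\xi$ and $y_2=0$. The control $(\dot\xi,0)$ is the only admissible one, so it is optimal, although its trajectory is $C^1$ on no interval.

Here (S1) holds, and the drift and the control fields together are bracket generating. Thus (S2) cannot be replaced by optimality and a Lie algebra rank condition which involves the drift. The mechanism is that of the examples in \cite{Sussmann1986}.

\section{Conclusion}
\label{sec:conclusion}

Length minimizers of every smooth sub-Riemannian structure are smooth on an open dense set of times, and the same holds for H\"older calm solutions of control-affine problems. The difficulty in the smooth category is that neither an exact reduced problem nor a characteristic foliation need exist near the minimizer. We replaced both by objects which are selected by the actual extremal and are accurate to infinite order along it. The H\"older continuity of the distance absorbs the error in the boundary conditions, and the uniformity of the anchored estimates gives the smooth relation which excludes abnormal multipliers.

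The argument gives no information on the measure of the exceptional set, or on the behavior of the minimizer there. Two further questions are natural. One is to find how many derivatives of the structure are needed, in terms of its dimension and step, for minimizers to be $C^1$ on an open dense set. The other is to find bracket conditions which imply (S2) for systems with drift.

\appendix

\section{Technical proofs}

\subsection{Proof of Lemma~\ref{lem:splitting}}
\label{app:splitting}

Consider all triples made of a subinterval $I'$, a splitting $q=(x,y)\in\R^d\times\R^{n-d}$ and a smooth map $Y$ with $y(t)=Y(t,x(t))$ on $I'$. There is one with $d=n$. Choose one with $d$ minimal, and suppose that $x|_{I'}$ is not full.

Then some smooth function vanishes along $x|_{I''}$, for a subinterval $I''\subset I'$, without being flat along it. Among its partial derivatives which do not vanish along $x|_{I''}$, take one of least order. It is a first-order derivative of a function $\psi$ which does vanish along $x|_{I''}$. By continuity, $d\psi\neq0$ at $(t,x(t))$ for all $t$ in some subinterval of $I''$. Choose an interior time $t_*$ of this subinterval at which $x$ is differentiable. At $(t_*,x(t_*))$ we have
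\[
\partial_t\psi+D_x\psi\,\dot x(t_*)=0 .
\]
Since $d\psi\neq0$, this forces $\partial_{x_i}\psi\neq0$ for some $i$.

By the implicit function theorem, $x_i(t)$ is a smooth function of $t$ and of the other components of $x(t)$, for $t$ near $t_*$. After multiplication by a cutoff, this function is globally defined. Substituting it in $Y$ gives a triple with $d-1$ in place of $d$, a contradiction. \hfill$\square$

\subsection{Proof of Lemma~\ref{lem:calm}}
\label{app:calm}

Let $\sigma$ be such that the brackets of length at most $\sigma$ span $T_{q_f}M$. We use the following part of the ball--box theorem \cite{NSW1985,ABB2020}: there is $C>0$ such that every point $q$ near $q_f$ can be steered to $q_f$ by a control $w$ with $|w|\leq1$ in a time $\tau\leq C\dist(q,q_f)^{1/\sigma}$.

Let $\|u-\bar u\|_\infty\leq\varepsilon_0$, and apply this to $q=q_u(T)$. For $\varepsilon_0$ small we have $\tau\leq T/2$. Set $\omega=T/(T-\tau)$. Use the control $\omega u(\omega t)$ on $[0,T-\tau]$, followed by $w$. Since $X_0=0$, the first part traverses the curve $q_u$, so the resulting control is admissible for \eqref{eq:OCP}. All states and controls involved stay in a compact set independent of $u$. By optimality of $\bar u$, and because $L$ is locally Lipschitz,
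\[
J(\bar u)\leq\frac1\omega\int_0^TL(q_u,\omega u)\,dt+O(\tau)=J(u)+O(\tau).
\]
This is \eqref{eq:calm} with $\nu=1/\sigma$. \hfill$\square$

\subsection{Proof of Lemma~\ref{lem:symmetry}}
\label{app:symmetry}

\emph{Step 1 (The velocity is characteristic).} Let $F_i$ be the columns of $F$, and define the following functions of $(t,z)$:
\[
h_0=\Pi^\top f(t,\Xi),\qquad h_i=\Pi^\top F_i(t,\Xi)\quad(i\geq1).
\]
Then $\theta=\Pi^\top d\Xi-h_0\,dt$. For $i\geq1$, the function $h_i$ vanishes along $z$, by the condition $\nabla_vH=0$ and continuity. Since $z$ is full, $dh_i$ also vanishes along $z$.

Fix a time $t$ at which $z$ is differentiable and the state and adjoint equations hold, and set $\zeta=\frac d{dt}\hat z(t)$. By \eqref{eq:liftsplit}, we have $dt(\zeta)=1$, $d\Xi(\zeta)=\dot{\bar x}$ and $d\Pi(\zeta)=\dot p$. First,
\[
\theta(\zeta)=p^\top(\dot{\bar x}-f)=p^\top F\bar v=0 .
\]
Next, freeze the control at the value $\bar v(t)$. The function $h_0+\sum_i\bar v_i(t)h_i$ is the composition of $H$, taken with $p^0=0$, with the map $(t,z)\mapsto(t,\Xi,\Pi)$. At the point $\hat z(t)$ we therefore have
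\[
dh_0=dh_0+\sum_i\bar v_i(t)\,dh_i=\partial_tH\,dt-\dot p^\top d\Xi+\dot{\bar x}^\top d\Pi .
\]
In particular $dh_0(\zeta)=\partial_tH$. Since $d\theta=\sum_ld\Pi_l\wedge d\Xi_l-dh_0\wedge dt$, we obtain
\[
\iota_\zeta d\theta=\dot p^\top d\Xi-\dot{\bar x}^\top d\Pi-dh_0(\zeta)\,dt+dh_0=0 .
\]

\emph{Step 2 (Construction of the fields).} Let $A(t,z)$ be the matrix of the linear map $\eta\mapsto(\theta(\eta),\iota_\eta d\theta)$. Its columns are indexed by the coordinates $(t,z)$. By Step~1, the vector $(1,\dot z(t))$ lies in $\ker A(\hat z(t))$ for a.e.\ $t$. At such times, the column of $t$ is a combination of the other columns.

The set of times where $A(\hat z(t))$ has maximal rank is open in $I$, so it contains such a time. In Remark~\ref{rem:rank} we may thus select only columns belonging to $z$. Let $b$ be the corresponding coordinates and $a$ the remaining ones, with $a_0=t$.

Near the graph, there is a unique smooth field $Z_j=\partial_{a_j}+B_j\cdot\partial_b$ which is annihilated by the selected rows of $A$. At points of the graph, the fields $Z_0,\dots,Z_\kappa$ form a basis of $\ker A$. Expanding the velocity in this basis gives (b). Moreover, $\theta(Z_j)$ and $\iota_{Z_j}d\theta$ vanish along $z$. They are flat along $z$ because $z$ is full.

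\emph{Step 3 (Commutation).} We use the identities
\begin{align*}
\theta([Z_i,Z_j])&=Z_i\big(\theta(Z_j)\big)-Z_j\big(\theta(Z_i)\big)-(\iota_{Z_i}d\theta)(Z_j),\\
\iota_{[Z_i,Z_j]}d\theta&=\mathcal L_{Z_i}(\iota_{Z_j}d\theta)-\iota_{Z_j}d(\iota_{Z_i}d\theta),
\end{align*}
where $\mathcal L$ is the Lie derivative. By Step~2, both right-hand sides vanish along $z$. Hence $[Z_i,Z_j]\in\ker A$ at every point of the graph. This bracket has no component along $\partial_a$, so its coefficients in the basis $Z_0,\dots,Z_\kappa$ are all zero. It therefore vanishes along $z$, and it is flat along $z$ by fullness. This proves (a). \hfill$\square$

\subsection{Proof of Lemma~\ref{lem:anchor}}
\label{app:anchor}

The estimation of Taylor remainders by integration along an arc goes back to Whitney \cite{Whitney1934b}.

\emph{(i)} Set $R_{\alpha,k}(t;s)=c_\alpha(t)-c^\circ_{\alpha,k}(t;s)$. It vanishes at the anchor $t=s$. We argue by induction on $k$, for all $\alpha$ at once. For $k=0$, the estimate \eqref{eq:anchor} is the Lipschitz continuity of $c_\alpha$. For $k\geq1$, differentiating the reference and using \eqref{eq:chain} gives
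\[
\frac{d}{dt}R_{\alpha,k}(t;s)=\sum_{j=0}^\kappa R_{\alpha+e_j,k-1}(t;s)\,\dot a_j(t)\qquad\text{for a.e.\ }t .
\]
Integrating from $s$ to $t$, we obtain \eqref{eq:anchor} with
\[
C_{\alpha,k}=\frac1{k+1}\sum_{j=0}^\kappa C_{\alpha+e_j,k-1}\|\dot a_j\|_\infty .
\]
This constant depends neither on the anchor $s$ nor on $t$.

\emph{(ii)} Whitney's extension theorem \cite{Whitney1934} states the following. Let $S\subset\R^N$ be compact, and let $g_\alpha:S\to\R$, $\alpha\in\N^N$, be functions such that, for all $\alpha$ and $k$,
\[
\Big|g_\alpha(w')-\sum_{|\beta|\leq k}g_{\alpha+\beta}(w)\frac{(w'-w)^\beta}{\beta!}\Big|\leq C_{\alpha,k}|w'-w|^{k+1},\qquad w,w'\in S .
\]
Then there is a smooth function $h$ on $\R^N$ with $\partial^\alpha h=g_\alpha$ on $S$ for every $\alpha$.

Since $a_0(t)=t$, we have $|t-s|\leq|a(t)-a(s)|$. The functions $g_\alpha(a(t)):=c_\alpha(t)$ are thus well defined on the compact set $S=a(I)$, and by \eqref{eq:anchor} they satisfy the above condition. The resulting function $h$ satisfies $h(a(t))=c_0(t)$ on $I$. \hfill$\square$

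\end{document}
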